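\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\real{{\mathbb R}}
\def\integer{{\mathbb Z}}
\def\torus{{\mathbb T}}
\def\BB{{\mathcal B}}
\def\DD{{\mathcal D}}
\def\LL{{\mathcal L}}
\def\MM{{\mathcal M}}
\def\VV{{\mathcal V}}
\def\XX{{\mathcal X}}
\def\bE{{\mathbf E}}
\def\bM{{\mathbf M}}
\def\bA{{\mathbf A}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[The exact essential spectral radius]
{The exact essential spectral radius on anisotropic Sobolev spaces: $C^1$ foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the essential spectral radius of the transfer operator of a $C^\infty$ Anosov diffeomorphism on a scale of anisotropic spaces of Sobolev type, assuming that the stable bundle is $C^1$. One space of the scale gives exactly the bound of Kitaev and Baladi--Tsujii. Another, a Hilbert space, gives a strictly smaller value on open sets of diffeomorphisms in every dimension $d\ge3$. With no assumption on the foliations, we prove that the Baladi--Tsujii bound is an equality on their spaces, and that on surfaces no Banach space of the same regularity does better.
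\end{abstract}
\maketitle

\section{Introduction}

Throughout, $\XX$ is a compact connected Riemannian manifold of dimension $d$, and $T$ is a transitive $C^\infty$ Anosov diffeomorphism of $\XX$, with stable and unstable bundles $E^s$, $E^u$ of dimensions $d_s$, $d_u$. Given a nowhere vanishing $g\in C^\infty(\XX,\mathbb C)$, we study the transfer operator
$$\LL\varphi=g\cdot(\varphi\circ T)\,.$$
The Perron--Frobenius operator $\MM$ of $T$ is the operator associated with $T^{-1}$ and $g=|\det DT^{-1}|$, so each result below applies to $\MM$ after exchanging $E^s$ and $E^u$. Set $g_n=\prod_{k<n}g\circ T^k$ and
$$\nu_n=\|DT^n|_{E^s}\|\,,\quad \lambda_n=\|(DT^n|_{E^u})^{-1}\|^{-1}\,,\quad J_n=|\det DT^n|_{E^u}|\,.$$

Fix $p<0<s$. When the stable foliation is $C^\infty$, Baladi \cite{Ba} introduced spaces $W^{p,s-p,t}(\XX)$, $1<t<\infty$, with $p$ derivatives in $L^t$ in all directions and $s-p$ further derivatives along stable leaves. For $g=1$ she proved that the essential spectral radius $\rho_{ess}$ of $\LL$ on this space is at most
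\begin{equation}\label{old}
\lim_{n\to\infty}\Bigl(\sup_\XX|\det DT^n|^{-1/t}\cdot\sup_\XX\max(\lambda_n^p,\nu_n^s)\Bigr)^{1/n}.
\end{equation}
Baladi and Gou\"ezel \cite{BG} obtained a bound of this type for weights and $C^{1+\alpha}$ bundles, when $|p|$ and $s$ are small. Other spaces need no assumption on the foliations \cite{BKL,GL,BT1}. The best bound known to us is that of Baladi and Tsujii \cite[Theorem 1.1, Lemma 1.4]{BT2}. They construct a space containing $C^{s'}$ for $s'>s$, made of distributions of order $|p'|$ for all $p'<p$, on which $\rho_{ess}$ does not exceed Kitaev's \cite{Ki} number
\begin{equation}\label{kit}
\rho_1^{(p,s)}=\lim_{n\to\infty}\Bigl(\int_\XX|g_n|\max(\lambda_n^p,\nu_n^s)\Bigr)^{1/n}.
\end{equation}
In view of the exact formulas for expanding maps \cite{CI,GuL}, they state their belief that this bound is optimal.

\medskip

In Section~\ref{exact} we assume only that $E^s$ is $C^1$. This holds under the open condition that $\sup\nu_n\lambda_n^{-1}\|DT^n|_{E^u}\|<1$ for some $n$ \cite{HPS}, hence always if $d_u=1$. We define spaces $B^{p,s}_{t,r}(\XX)$ for all $p<0<s$ and $1\le t\le r\le\infty$, $t<\infty$, with integrability $r$ along stable leaves and $t$ across them. For a $C^\infty$ foliation, $B^{p,s}_{2,2}=W^{p,s-p,2}$.

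Our main result (Theorem~\ref{main}) gives the exact value of $\rho_{ess}$ on each of these spaces. For $r=t\ge2$ it is the larger of the two numbers
\begin{equation}\label{new}
\begin{gathered}
\lim_{n\to\infty}\Bigl(\sup_\XX|g_n|\,|\det DT^n|^{-1/t}\nu_n^s\Bigr)^{1/n},\\
\limsup_{n\to\infty}\ \sup_{W,\eta}\Bigl(\int_{T^{-n}W}|g_n|^t\,|(T^n)^*\eta|^{pt}\,J_n^{-1}\Bigr)^{1/tn}.
\end{gathered}
\end{equation}
Here $W$ is a stable disc of unit size, and $\eta$ is a conormal field along $W$ which has length one at the centre and is \emph{parallel}, that is, invariant under the stable holonomies. In the setting of \cite{Ba}, and for $t\ge2$, this is also the exact value on $W^{p,s-p,t}$ (Proposition~\ref{triebel}). It never exceeds \eqref{old}. For $(t,r)=(1,\infty)$ the exact value is $\rho_1^{(p,s)}$ (Proposition~\ref{avg}).

In \eqref{new} the covector is chosen before integrating. If the least expanded conormal direction turns along the leaves, no parallel field can follow it, and the integral is smaller than the Lyapunov exponents suggest. We deduce (Theorem~\ref{below}) that in each dimension $d\ge3$ there are open sets of Anosov diffeomorphisms for which $g=1$ gives
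$$\rho_{ess}(\LL|_{B^{p,s}_{2,2}})<\rho_1^{(p,s)}.$$

\smallskip

Two further results hold with no assumption on the foliations. On the spaces of \cite{BT2}, $\rho_{ess}$ equals $\rho_1^{(p,s)}$ (Proposition~\ref{BT}). The infimum of $\rho_{ess}$ over \emph{all} Banach spaces between $C^s$ and the distributions of order $|p|$ is the essential decorrelation radius, as was expected in \cite[Remark 1.3]{Ba}. On surfaces this infimum is $\rho_1^{(p,s)}$ (Theorem~\ref{all}).

\smallskip

The closest antecedent of the second line of \eqref{new} is Tsujii's upper bound \cite{Ts} for self-covering maps on isotropic Sobolev spaces, in which a supremum over covectors stands outside a sum over inverse branches. The gain from transversality is already in \cite{AGT}. Mixed norms come from \cite{BT2}. Our treatment of nonsmooth foliated charts is in the spirit of Alinhac's paracomposition \cite{Al}, whose use was proposed in \cite{Ba}. For lower bounds on decorrelation see \cite{CE}, and for lower bounds valid on large classes of spaces, in the case of interval maps, see \cite{BS}.

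\smallskip

Three questions remain open.

\begin{remark}[H\"older foliations]
Formula \eqref{new} involves the derivative of the holonomy. We have no substitute for it when $E^s$ is only H\"older.
\end{remark}

\begin{remark}[The best radius in higher dimension]
If $d\ge3$ we obtain in general only two bounds for the infimum over all spaces. Both can be attained. For toral automorphisms the answer depends on arithmetic, which by itself can beat $\rho_1^{(p,s)}$ on a space built for the purpose (Remark~\ref{tori}).
\end{remark}

\begin{remark}[The range $1<t<2$]
Here Theorem~\ref{main} expresses $\rho_{ess}$ through norms of vector-valued Fourier multipliers. We evaluate them only if $d_u=1$, and we do not transfer the upper bound to $W^{p,s-p,t}$.
\end{remark}

\section{Computing the essential spectral radius}\label{exact}

\subsection{Preliminaries}
In this section $E^s$ is $C^1$, the numbers $p,s,t,r$ are fixed as above, and $q=s-p$. Transitivity is used only in Proposition~\ref{avg}. Constants $C$ do not depend on the iterate $n$. Limits and terms $o(1)$ are taken with $n$ fixed, unless $n\to\infty$ is indicated.

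Take finitely many small $C^\infty$ charts with values in $\real^{d_s}\times\real^{d_u}$, in which $E^s$ is horizontal at the origin. In the $i$th chart the stable plaques are the graphs of maps $\gamma_i(\cdot,y)$, with $\gamma_i(0,y)=y$. The map $\Phi_i(x,y)=(x,\gamma_i(x,y))$ is $C^1$-close to the identity, and its $x$-derivatives of all orders are bounded. Let $V_i\subset\XX$ correspond to a box in the variables $(x,y)$, and arrange that the boxes of half the size cover $\XX$. Cutting off $\gamma_i-y$ outside the box, we extend $\Phi_i$ to a diffeomorphism of $\real^d$ which is the identity far away and satisfies $\|D\Phi_i^{\pm1}\|\le2$.

We call $w=(x,y)$ the \emph{straightened coordinates}, and write $\zeta=(\xi,\eta)$ for the dual variables. Then $(E^s)^\perp=\{\xi=0\}$, and the parallel conormal fields are the forms $\eta\cdot dy$. Locally $T^n$ reads
\begin{equation}\label{skew}
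S(x,y)=(F(x,y),G(y))\,,
\end{equation}
where $S$ is $C^1$, and $F$ has bounded $x$-derivatives of all orders.

\begin{lemma}[Lipschitz jets]\label{jets}
Each derivative $\partial_x^\alpha\gamma_i$ is Lipschitz.
\end{lemma}

\begin{proof}
We work before the cut-off. Put $u=\gamma_i(\cdot,y')-\gamma_i(\cdot,y)$. By interpolation, it suffices to prove $\|D^ku\|_\infty\le C_k|y-y'|$ for large $k$.

Fix an iterate $T^n$ which at least halves the $x$-component of stable vectors in all charts. Near a given point, write it as $(T_1,T_2)$ in smooth charts, with image in a half-size box. If $|y-y'|$ is small, the two plaques are sent into the graphs of some $\tilde\gamma$ and $\tilde\gamma+\tilde u$, whose parameters differ by at most $L|y-y'|$, with $L\ge1$ fixed. The function $H=T_2-\tilde\gamma\circ T_1$ vanishes on the first plaque. Evaluating it on the second gives $Eu=\tilde u\circ F'$, where
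$$F'(x)=T_1(x,\gamma_i(x,y'))\,,\quad E(x)=\int_0^1\partial_2H(x,\gamma_i(x,y)+\tau u(x))\,d\tau\,.$$
The matrix $E$ is close to the map induced by $DT^n$ on $T\XX/E^s$. So $E^{-1}$ and $F'$ are bounded in every $C^k$, and $\|DF'\|\le1/2$. Differentiating, and interpolating the lower derivatives of $\tilde u$, we get
$$|D^ku|\le C2^{-k}\|D^k\tilde u\|_\infty+C_k\|\tilde u\|_\infty\,,$$
with $C$ independent of $k$. Let $m(\delta)$ be the supremum of $\|D^ku\|_\infty$ over all charts and all $|y-y'|\le\delta$. It is bounded, so for large $k$ we have $m(\delta)\le m(L\delta)/(2L)+C_k'\delta$ for all $\delta$. Hence $\sup_\delta m(\delta)/(\delta+\epsilon)\le2C_k'$ for every $\epsilon>0$.
\end{proof}

\subsection{Elementary spaces and symbolic calculus}
Let $L^{t,r}$ be the space of functions on $\real^d$ with finite norm
$$\|u\|_{t,r}=\bigl\|\,\|u(x,y)\|_{L^r(dx)}\bigr\|_{L^t(dy)}\,.$$
Let $L^{t,r}_N$ consist of the functions whose $x$-derivatives up to order $N$ are in $L^{t,r}$. Unless otherwise stated, operator norms refer to $L^{t,r}$.

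Take $\psi\ge0$ in $C_c^\infty((1/2,2))$ with $\sum_{j\in\integer}\psi(2^{-j}\cdot)=1$ on $(0,\infty)$, and $\tilde\psi\in C_c^\infty((1/4,4))$ equal to $1$ on $[1/2,2]$. Put $\Delta_j=\psi(2^{-j}|D|)$ for $j\ge1$, and $\Delta_0=1-\sum_{j\ge1}\Delta_j$. Define $\tilde\Delta_j$ similarly, so that $\tilde\Delta_j\Delta_j=\Delta_j$. Let $Q_l$, $\tilde Q_l$ be the same operators in the variable $x$ alone. Dropping the chart index, set
$$P_ju=\bigl(\Delta_j(u\circ\Phi^{-1})\bigr)\circ\Phi\,,$$
and define $\tilde P_j$ likewise. Thus $P_j$ is the dyadic decomposition of the \emph{smooth} chart, read in straightened coordinates.

\begin{lemma}[Commutators]\label{comm}
For each $N$, the $P_j$ are uniformly bounded on $L^{t,r}_N$. Moreover $\|[Q_l,P_j]\|\le C2^{-l}$, and $\|Q_lP_j\|\le C_N2^{-N(l-j)}$ for $l\ge j$. The same holds with tildes.
\end{lemma}

\begin{proof}
For $j\ge1$ the kernel of $P_j$ is
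$$k_j(w,w')=2^{jd}k\bigl(2^j(\Phi w-\Phi w')\bigr)\,|\det D\Phi(w')|\,,$$
with $k$ a Schwartz function, and the case $j=0$ is similar. By Lemma~\ref{jets}, both $(\partial_x+\partial_{x'})^\alpha k_j$ and $2^{-j|\alpha|}\partial_x^\alpha k_j$ are $O(2^{jd}(1+2^j|w-w'|)^{-d-1})$. Such kernels are uniformly bounded on $L^{t,r}$. The first estimate gives the bound on $L^{t,r}_N$. It also shows that $P_j$ commutes with the translation by $(z,0)$ up to $O(|z|)$, whence the commutator bound. The second estimate gives the last claim.
\end{proof}

A \emph{symbol} is a bounded, uniformly continuous map $w\mapsto\sigma(w,\cdot)$ into the Schwartz space. With $\check\sigma$ the inverse Fourier transform in $\zeta$, put
$$\Op_h(\sigma)u(w)=\int\check\sigma(w,z)\,u(w-hz)\,dz\,.$$
Write $|\zeta|_w=|D\Phi(w)^{-tr}\zeta|$ for the length of a covector in the smooth chart. Let $S$ be $T^n$ in a pair of straightened charts, let $S^*u=u\circ S$, and let $Lu=\beta\cdot S^*u$, with $\beta$ continuous and compactly supported in the domain of $S$. By \eqref{skew}, $L$ is bounded on $L^{t,r}$.

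\begin{lemma}[Symbolic calculus]\label{calc}
As $h=2^{-j}\to0$, the following identities hold up to operators of norm $o(1)$.
\begin{enumerate}
\item $P_j=\Op_h(\psi(|\zeta|_w))$, and similarly for $\tilde P_j$.
\item $\Op_h(\sigma)\Op_h(\sigma')=\Op_h(\sigma\sigma')$. One factor may also be a Schwartz function of $\xi$ alone, or a bounded uniformly continuous function of $w$ alone.
\item $\Op_h(\sigma)L=S^*\Op_h(\sigma^L)$, where $\sigma^L(Sw,\zeta)=\beta(w)\sigma(w,DS_w^{tr}\zeta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
An operator $u\mapsto\int R_h(w,z)u(w-hz)\,dz$ has norm at most $\int\sup_w|R_h(w,z)|\,dz$. In (1) and (2) the difference of the two sides has this form, and the integral tends to zero by dominated convergence. For (1) we use that $(\Phi(w)-\Phi(w-hz))/h\to D\Phi(w)z$ uniformly in $w$. For (2) we use that $\check\sigma'(w-hz,\cdot)\to\check\sigma'(w,\cdot)$ uniformly in $w$.

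In the right side of (3), the points outside a fixed small neighbourhood of $Sw$ contribute $O(h)$. Inside it, take $w'$ as variable of integration, where $Sw'$ is the argument of $u$. The argument for (1) then applies, with $S$ in place of $\Phi$ and a cut-off of $S^*u$ in place of $u$.
\end{proof}

We also use the standard nonstationary phase estimate. Let $S$ be a $C^\infty$ diffeomorphism between open subsets of a Euclidean space, and let $\beta$ be $C^\infty$ with compact support in its domain. Suppose that
\begin{equation}\label{NS}
\sup_{\supp\beta}\|DS\|\le2^{k-j-5}\quad\text{or}\quad\sup_{\supp\beta}\|(DS)^{-1}\|\le2^{j-k-5}\,.
\end{equation}
Then repeated integration by parts shows that the kernel of $\Delta_k\beta S^*\tilde\Delta_j$, and each of its derivatives, is $O(2^{-N\max(j,k)}(1+|w|+|w'|)^{-N})$ for all $N$. The constants are uniform over bounded families of $S$ and $\beta$.

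\subsection{Banach spaces $B^{p,s}_{t,r}(\XX)$ and the matrix of $\LL$}
Let $\{\theta_i\}$ be a $C^\infty$ partition of unity subordinate to $\{V_i\}$. Let $\tilde\theta_i\in C_c^\infty(V_i,[0,1])$ equal $1$ on $\supp\theta_i$.

\begin{definition}
Let $\bE$ be the space of families $u=(u_{ijl})$ in $L^{t,r}$, $j,l\ge0$, with finite norm
$$\|u\|=\Bigl(\sum_{i,j,l}2^{(pj+ql)t}\|u_{ijl}\|_{t,r}^t\Bigr)^{1/t}.$$
For a distribution $\varphi$ on $\XX$, put $(\iota\varphi)_{ijl}=Q_lP_j(\theta_i\varphi)$, where $\Delta_j$ is applied in the smooth chart before straightening. Then $B^{p,s}_{t,r}(\XX)=\{\varphi\mid\iota\varphi\in\bE\}$, with the norm $\|\iota\varphi\|$.
\end{definition}

For $p<0$, let $\DD^p$ be the Banach space of distributions which are continuous for the $C^{|p|}$ norm on smooth test functions. The map $\pi u=\sum\tilde\theta_i\tilde P_j\tilde Q_lu_{ijl}$ is bounded from $\bE$ to $\DD^{p'}$ for $p'<p$, and $\pi\iota$ is the identity. With the last bound of Lemma~\ref{comm}, this gives
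$$C^{s'}\subset B^{p,s}_{t,r}\subset\DD^{p'}\qquad(s'>s,\ p'<p)\,.$$
The operators $\bM_n=\iota\LL^n\pi$ satisfy $\bM_n\bM_{n'}=\bM_{n+n'}$. For a pair of charts $(i',i)$, which we omit from the notation, the entries of $\bM_n$ are
$$M_{km,jl}=Q_mP_kL\tilde P_j\tilde Q_l\,,\qquad L=\beta S^*,\quad\beta=\theta_{i'}\,g_n\,(\tilde\theta_i\circ T^n)\,.$$

\begin{lemma}[Boundedness and compact parts]\label{bdd}
Each $\bM_n$ is bounded on $\bE$. There is $K$ so that the entries with $|k-j|>K(n+1)$ form a compact operator, and so does any set of entries with bounded $j$. For $|k-j|\le K(n+1)$,
\begin{equation}\label{diag}
2^{p(k-j)+q(m-l)}\|M_{km,jl}\|\le C(n)\,2^{-q|m-l|}\,.
\end{equation}
\end{lemma}

\begin{proof}
The operator $P_kL\tilde P_j$ is bounded on $L^{t,r}_N$ uniformly in $j$ and $k$. So $\|M_{km,jl}\|\le C(n,N)\min(1,2^{-N(m-l)})$, which gives \eqref{diag}. If $K$ is large and $|k-j|>K(n+1)$, then \eqref{NS} holds in the smooth charts, so $\|M_{km,jl}\|\le C(n,N)2^{-N(j+k+m)}$. The weighted norms of these entries are summable. By Lemma~\ref{comm}, so are those of the entries with bounded $j$. Finally, each entry is compact, because $\tilde\theta_i\tilde P_j$ is compact by Ascoli's theorem.
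\end{proof}

In particular, $\bM_0$ is a bounded projector onto $\iota(B^{p,s}_{t,r})$. Hence $B^{p,s}_{t,r}$ is complete and $\LL$ is bounded on it. If $\|\cdot\|_e$ denotes the distance to the compact operators, then
$$\rho_{ess}(\LL|_{B^{p,s}_{t,r}})=\lim_{n\to\infty}\|\bM_n\|_e^{1/n}\,.$$

\subsection{The essential spectral radius of $\LL$}
Define $L^{t,r}(\XX)$ by the norm $\sum_i\|\theta_if\|_{t,r}$. Let $S_n$ be the norm on this space of the positive operator
$$K_nf=|g_n|\,\nu_n^s\cdot(f\circ T^n)\,.$$
The sequence $S_n$ is submultiplicative.

For $w\in V_i$ and $\eta\in\real^{d_u}$, let $|\eta|_{n,w}$ be the Riemannian length of $(T^n)^*(\eta\cdot dy)$ at $T^{-n}w$. Put $\omega_n=(|g_n|\,|\det DT^n|^{-1/t})\circ T^{-n}$. Call a Schwartz function $v$ on $\real^{d_u}$ \emph{admissible} if $\|v\|_t\le1$ and $\hat v$ is supported in $\{1/16\le|\eta|\le16\}$. Set
$$U_n=\sup_{i,y,v}\Bigl(\int(\tilde\theta_i\omega_n)(x,y)^t\,\bigl\||D|_{n,(x,y)}^p\,v\bigr\|_t^t\,dx\Bigr)^{1/t},$$
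where $v$ is admissible and $|D|^p_{n,w}$ is the Fourier multiplier $|\eta|^p_{n,w}$.

\begin{theorem}\label{main}
Let $T$ be a $C^\infty$ Anosov diffeomorphism with $C^1$ stable bundle. For all $p<0<s$ and $1\le t\le r\le\infty$ with $t<\infty$,
$$\rho_{ess}(\LL|_{B^{p,s}_{t,r}(\XX)})=\max\Bigl(\lim_{n\to\infty}S_n^{1/n},\ \limsup_{n\to\infty}U_n^{1/n}\Bigr)\,.$$
\end{theorem}

The theorem rests on two lemmas, proved in \S\ref{pLY} and \S\ref{plow}. Let $\Pi_\Lambda$ be the projection of $\bE$ onto the components with $l<\Lambda$.

\begin{lemma}[Lasota--Yorke bounds]\label{LY}
\ \begin{enumerate}
\item For each $n\ge1$ there is $\Lambda$ with $\|\bM_n(1-\Pi_\Lambda)\|_e\le Cn^2S_n$.
\item For each $\Lambda$ and all $n\ge1$, $\|\Pi_\Lambda\bM_n\Pi_\Lambda\|_e\le C(\Lambda)\,n\,U_n$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Lower bound]\label{low}
For $n\ge1$, $\|\bM_n\|_e\ge\max(S_n,U_n)/(Cn)$.
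\end{lemma}

\begin{proof}[Proof of Theorem~\ref{main} using the lemmas]
Lemma~\ref{low} gives one inequality. Let $\rho$ exceed the claimed value. Choose $n$, and then $\Pi=\Pi_\Lambda$, so that $\bM=\bM_n$ and $\bA=\bM(1-\Pi)$ satisfy $\|\bA\|_e\le\rho^n$. By Lemma~\ref{LY}(2), $\|\Pi\bM^k\Pi\|_e=O(\rho^{nk})$. Now
\begin{align*}
\bM^k\Pi&=\bA^k\Pi+\sum_{i<k}\bA^i\bM\,(\Pi\bM^{k-1-i}\Pi)\,,\\
\bM^k&=\bA^k+\sum_{i<k}(\bM^{k-i}\Pi)\bA^i\,.
\end{align*}
The first identity gives $\|\bM^k\Pi\|_e=O(k\rho^{nk})$. The second then gives $\|\bM^k\|_e=O(k^2\rho^{nk})$.
\end{proof}

\subsection{Formulas involving averaged hyperbolicity exponents}
The $L^1$ norm of the kernel of a multiplier is unchanged by a linear change of variable. Therefore, if $|\cdot|'$ is a Euclidean norm within a factor $C$ of $|\cdot|_{n,w}$, and $v$ is admissible,
\begin{equation}\label{dyad}
\frac1C\sup_a2^{pa}\|\psi(2^{-a}|D|')v\|_t\le\bigl\||D|^p_{n,w}v\bigr\|_t\le C\sum_a2^{pa}\|\psi(2^{-a}|D|')v\|_t\,.
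\end{equation}
Only the integers $a$ with $\lambda_n(T^{-n}w)/C\le2^a\le C^n$ contribute.

Define $U_n^-$ like $U_n$, replacing $\||D|^p_{n,w}v\|_t$ by $|\eta|^p_{n,w}$ and taking the supremum over $|\eta|=1$. Define $U_n^+$ by using $\lambda_n(T^{-n}w)^p$ instead. Changing variables by $T^n$ along the leaves, and covering unit discs by plaques, we see that $\limsup(U_n^-)^{1/n}$ is the second number in \eqref{new}.

\begin{proposition}\label{avg}
\ \begin{enumerate}
\item We have $U_n^-\le U_n\le CU_n^+$. If $t\ge2$ then $U_n\le CnU_n^-$. If $t=1$ or $d_u=1$ then $U_n\ge U_n^+/C$.
\item $\lim(U_n^+)^{1/n}=\lim\bigl(\int_\XX|g_n|^t\lambda_n^{pt}\bigr)^{1/tn}$.
\item If $r=t$, then $\lim S_n^{1/n}$ is the first number in \eqref{new}. If $r=\infty$, it is $\lim\bigl(\int_\XX|g_n|^t\nu_n^{st}\bigr)^{1/tn}$.
\end{enumerate}
In particular, $\rho_{ess}$ is given by \eqref{new} if $r=t\ge2$, and equals $\rho_1^{(p,s)}$ if $(t,r)=(1,\infty)$.
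\end{proposition}

\begin{proof}
(1) Normalised functions $e^{i\eta\cdot y}\chi(\epsilon y)$, with $\hat\chi\in C^\infty_c$ and $\epsilon\to0$, give $U_n\ge U_n^-$. Summing the geometric series in \eqref{dyad} gives $U_n\le CU_n^+$. If $d_u=1$, then $U_n^-$ and $U_n^+$ are comparable. If $t=1$, take $v$ with $\hat v$ a nonzero constant on the unit sphere, and use $\|f\|_1\ge\sup|\hat f|$.

Let $t\ge2$. Fix $i$, $y$, $a$, and a cut-off $\chi$ supported in an annulus and equal to $1$ on $\{1/16\le|\eta|\le16\}$. Consider the operator
$$v\mapsto\psi(2^{-a}|D|_{n,(x,y)})\chi(D)v\,(z)\,,$$
with values in the functions of $(x,z)$, for the fixed measure $(\tilde\theta_i\omega_n)^t\,dx\,dz$. Its $L^\infty$ norm is at most $C$. By Plancherel's theorem, the square of its $L^2$ norm is at most $C2^{-pat}(U_n^-)^t$. By the Riesz--Thorin theorem, its $L^t$ norm is at most $C2^{-pa}U_n^-$. Sum over $a$ in \eqref{dyad}.

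(2) Let $\phi_n$ be $|g_n|^t\lambda_n^{pt}$ or $|g_n|^t\nu_n^{st}$. By \cite[Lemma 1.4 and \S3]{BT2}, $\int\phi_n$ has the same growth rate as the least sum $\sum_U\sup_U\phi_n/J_n$ over subcovers of the $n$th dynamical refinement of a generating cover. (To isolate one term in \eqref{kit}, take the other exponent large.) So, for small fixed $\epsilon$,
\begin{equation}\label{sep}
\sum_{w\in E}\frac{\phi_n(w)}{J_n(w)}\le e^{o(n)}\int\phi_n\qquad(n\to\infty)
\end{equation}
uniformly over $(n,\epsilon)$-separated sets $E$.

Let $W$ be a plaque. By the local product structure, points of $T^{-n}W$ which are $2\epsilon$-apart in the leaf are $(n,\epsilon)$-separated. Cut $T^{-n}W$ into pieces of unit size, and choose in each a point where $\phi_n/J_n$ is largest. These points form a bounded number of separated sets, so \eqref{sep} gives the upper bound for $U_n^+$. The lower bound follows by integrating over $y$.

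(3) The case $r=t$ is a change of variables. If $r=\infty$, testing on $f=1$ gives the lower bound. For the upper bound, change variables by $G$, noting that $|\det DG|$ is comparable to $J_n$. We get
$$S_n^t\le C\sup_W\sum_{W'}\sup_{W'}\phi_n/J_n\,,$$
where $W'$ runs over the plaques of a chart which $T^n$ sends into a slightly enlarged plaque $W$. Apply \eqref{sep} as before.
\end{proof}

\subsection{Proof of the Lasota--Yorke bounds}\label{pLY}

\begin{proof}[Proof of Lemma~\ref{LY}]
Write $h=2^{-j}$, $a=k-j$ and $c=m-l$. By Lemma~\ref{bdd}, we may assume that $|a|\le K(n+1)$ and that $j$ is as large as we wish.

\smallskip
(1) Let $\alpha(a,c)=\limsup\|M_{km,jl}\|$ as $\min(j,l)\to\infty$. Decompose the matrix into diagonals. By \eqref{diag} and dominated convergence,
\begin{equation}\label{sum}
\limsup_{\Lambda\to\infty}\|\bM_n(1-\Pi_\Lambda)\|_e\le C\sum_{i,i'}\sum_{a,c}2^{pa+qc}\alpha(a,c)\,.
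\end{equation}

By Lemma~\ref{comm}, $M_{km,jl}=P_kQ_mL\tilde Q_l\tilde P_j+o(1)$. We have $\|\partial_xF\|\le C_1\nu_n$ and $\|(\partial_xF)^{-1}\|\le C^n$. Let $\chi_c\in C^\infty(\XX,[0,1])$ equal $1$ where $C_1\nu_n\ge2^{c-5}$, and vanish where $C_1\nu_n\le2^{c-6}$. The estimate following \eqref{NS}, applied on each plaque, shows that $Q_m(1-\chi_c)L\tilde Q_l=o(1)$. Hence
$$\alpha(a,c)\le C\|\chi_cL\|\le C2^{-sc}S_n\,.$$
The same estimate shows that $\alpha(a,c)=0$ unless $-Cn\le c\le C$.

We claim that also $\alpha(a,c)=0$ if $a<c-C_2$, for a large constant $C_2$. There is $\epsilon_0>0$ such that a covector with $|\xi|\le\epsilon_0|\zeta|$ is shortened at most by a factor $C$ under any $(T^n)^*$, $n\ge0$. Let $\chi(\xi)$ be a cut-off equal to $1$ near $0$ and supported in $\{|\xi|\le\epsilon_0/8\}$. There is $C_0$ so that $\tilde Q_l=\chi(hD_x)\tilde Q_l$ for $l\le j-C_0$. By Lemma~\ref{calc},
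$$P_kL\tilde P_j\chi(hD_x)=S^*\Op_h(\sigma)+o(1)\,,$$
and the choice of $\epsilon_0$ gives $\sigma=0$ when $a<-C$. Since $c\le C$, this settles the case $l\le j-C_0$.

If $l>j-C_0$, then $m-k>C_2-C_0$. So $Q_m=Q_m(1-\chi'(2^{-k}D_x))$, with a fixed cut-off $\chi'$ equal to $1$ on $\{|\xi|\le4\}$. Lemma~\ref{calc} gives $(1-\chi'(2^{-k}D_x))P_k=o(1)$. This proves the claim.

There remain $O(n^2)$ terms in \eqref{sum}. Each has $2^{pa+qc}\le C2^{sc}$, because $p<0$, and is therefore at most $CS_n$.

\smallskip
(2) It suffices to prove that, for $l,m<\Lambda$,
\begin{equation}\label{goal}
\limsup_{j\to\infty}\|M_{km,jl}\|\le C(\Lambda)2^{-pa}U_n\,.
\end{equation}
By Lemma~\ref{calc}, $P_kL\tilde P_j=S^*\Op_h(\sigma)+o(1)$, where
$$\sigma(w,\zeta)=\beta(S^{-1}w)\,\psi\bigl(2^{-a}|DS^{tr}\zeta|_{S^{-1}w}\bigr)\,\tilde\psi(|\zeta|_w)\,.$$
Since $\tilde Q_l$ is bounded from $L^{t,r}$ to $L^{t,r}_1$, in $\Op_h(\sigma)\tilde Q_l$ we may replace $\sigma$ by its restriction to $\xi=0$, with an error $O(h)$. The restricted symbol acts on the variable $y$ only. Also, $Q_m$ is bounded from $L^t$ to $L^{t,r}$. Changing variables by $S$, we obtain
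$$\|M_{km,jl}u\|_{t,r}\le C(\Lambda)\|\Op_h(\tau)\tilde Q_lu\|_t+o(1)\|u\|_{t,r}\,,$$
with $\tau(w,\eta)=|\det DT^n(T^{-n}w)|^{-1/t}\sigma(w,0,\eta)$.

Freeze the variable $y$ of $\tau$ at $y_0$. The symbol is supported in $\{1/8\le|\eta|\le8\}$, so \eqref{dyad} and the definition of $U_n$ give
\begin{equation}\label{frozen}
\Bigl(\int\|\tau(x,y_0,hD)v\|_t^t\,dx\Bigr)^{1/t}\le C2^{-pa}U_n\|v\|_t
\end{equation}
for $h=1$ and all $v\in L^t(\real^{d_u})$. By scaling, this holds for all $h$.

To unfreeze, take finitely many continuous functions $\chi_\alpha(y)\ge0$, supported within distance $\delta$ of points $y_\alpha$. We require $\sum\chi_\alpha^t\le1$, with equality on the support of $\tau$. Then
$$\|\Op_h(\tau)v\|_t^t=\sum_\alpha\|\chi_\alpha\Op_h(\tau)v\|_t^t\,.$$
Replace $\tau(x,y,\cdot)$ by $\tau(x,y_\alpha,\cdot)$ in the term of index $\alpha$. By uniform continuity, this changes the norm by at most $\epsilon(\delta)\|v\|_t$, where $\epsilon(\delta)\to0$ with $\delta$, uniformly in $h$. Next move $\chi_\alpha$ onto $v$, which costs $o(1)\|v\|_t$, and apply \eqref{frozen}. Letting $h\to0$ and then $\delta\to0$, we find
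$$\limsup_{h\to0}\|\Op_h(\tau)\|_{L^t(\real^{d_u})\to L^t(\real^d)}\le C2^{-pa}U_n\,.$$

Finally, $\tilde Q_l$ is the convolution in $x$ with a Schwartz function, and $\tau$ has bounded support in $x$. So
$$\|\Op_h(\tau)\tilde Q_lu\|_t\le C(\Lambda)\int(1+|x'|)^{-d}\,\bigl\|\Op_h(\tau)[u(x',\cdot)]\bigr\|_t\,dx'\,.$$
Since $r\ge t$, the inequalities of H\"older and Minkowski give \eqref{goal}.
\end{proof}

\subsection{Proof of the lower bound}\label{plow}

\begin{proof}[Proof of Lemma~\ref{low}]
Given a function $f_h$ in the chart $i$, with $h=2^{-j}$, let $u_h\in\bE$ have components $Q_lP_{j'}f_h$ for $|j'-j|\le6$, and zero otherwise. For both families $f_h$ below, Lemma~\ref{calc} gives $\sum_{|j'-j|\le6}P_{j'}f_h=f_h+o(1)$ in $L^{t,r}$. So $\bM_nu_h$ has components $Q_mP_kL(f_h+o(1))$.

The projections of $\bE$ onto the components with $k\ge j/2$ tend to zero uniformly on compact sets, since $t<\infty$. It therefore suffices to bound the norm of these components of $\bM_nu_h$ from below, relative to $\|u_h\|$.

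\smallskip
For $U_n$, fix $i$, $y_0$ and an admissible $v$, and let
$$f_h(x,y)=\chi(x)\,h^{-d_u/t}\,v((y-y_0)/h)\,,$$
with $\chi$ a cut-off equal to $1$ on the box. Lemma~\ref{comm} gives $\|u_h\|\le C2^{pj}$. As $\|f\|_{t,r}\le C\sup_m2^{qm}\|Q_mf\|_{t,r}$, the norm to be estimated is at least
$$\frac{2^{pj}}{Cn}\Bigl(\sum_{i'}\sum_{|a|\le Cn}2^{pa}\|P_{j+a}Lf_h\|_{t,r}-o(1)\Bigr)\,.$$
Apply Lemma~\ref{calc}. The main term is supported in a box, where the $L^{t,r}$ norm dominates the $L^t$ norm. Changing variables by $S$ and rescaling $y-y_0$, we see that $\liminf\|P_{j+a}Lf_h\|_{t,r}$ is at least
$$\frac1C\Bigl(\int\bigl((\theta_{i'}\circ T^{-n})\,\tilde\theta_i\omega_n\bigr)(x,y_0)^t\,\|\psi(2^{-a}|D|')v\|_t^t\,dx\Bigr)^{1/t}.$$
Here $|\eta|'$ is the length of the pull-back of $\eta\cdot dy$ in the smooth chart $i'$. Summing over $a$ and $i'$, and using \eqref{dyad}, gives $\|\bM_n\|_e\ge U_n/(Cn)$.

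\smallskip
For $S_n$, there are a chart $i$ and a continuous, compactly supported $A\ge0$ with $\|A\|_{t,r}\le1$ and $\|K_n(\tilde\theta_iA)\|\ge S_n/C$. If $r<\infty$, this follows from density. If $r=\infty$, first replace an almost extremal function by its supremum in $x$, times a cut-off in $x$, and then approximate it in $L^t(dy)$.

A fine grid partition of unity splits $A$ into a bounded number of functions, each a sum of bumps with small disjoint supports. Keeping one of them, we may assume that $A=\sum A_\alpha$ has this form. At a point of $\supp A_\alpha$, choose a unit covector $\zeta_\alpha\in(E^u)^\perp$ whose pull-back has length comparable to $\nu_n$. If the supports are small enough, the pull-back $\zeta'=(\xi',\eta')$ of the constant covector $\zeta_\alpha$ satisfies $|\xi'|\asymp|\zeta'|\asymp\nu_n$ over the whole of $\supp A_\alpha$.

Put $f_h=\sum A_\alpha e^{i\zeta_\alpha\cdot w/h}$. Lemma~\ref{comm} gives $\|u_h\|\le C2^{sj}$, and Lemma~\ref{calc} gives
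$$Q_{j+c}P_{j+a}Lf_h=\psi(2^{-c}|\xi'|)\,\psi(2^{-a}|\zeta'|_w)\,Lf_h+o(1)\,.$$
Only $O(n)$ pairs $(a,c)$ contribute. At each point, the sum of the two cut-off factors' products, weighted by $2^{pa+qc}$, is at least $\nu_n^s/C$. Since $|f_h|=A$, the triangle inequality gives $\|\bM_n\|_e\ge S_n/(Cn)$.
\end{proof}

\section{Comparison with Kitaev's bound}

\subsection{Below Kitaev's bound}
Let $d\ge3$, and let $T_0\in SL(d,\integer)$ have eigenvalues $0<\mu_0<1<\mu_1<\dots<\mu_{d-1}$. Such matrices exist, by Dirichlet's unit theorem in a totally real field of degree $d$. We have $\mu_0\mu_{d-1}<1<\mu_1$, so the stable bundle of any small perturbation of $T_0$ on $\torus^d$ is $C^1$.

\begin{theorem}\label{below}
Let $g=1$ and $\mu_0^s<\mu_1^p$, which holds if $s\ge-p$. There is a closed proper subspace $\VV_0\subset C^\infty(\torus^d,\real^d)$ with the following property. For each $V^*\notin\VV_0$ there is $\delta>0$ so that $T=T_0+\epsilon V$ satisfies
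$$\rho_{ess}(\LL|_{B^{p,s}_{2,2}})\le e^{-\delta}\rho_1^{(p,s)}$$
for all $V$ close enough to $V^*$ and all small enough $\epsilon>0$.
\end{theorem}

\begin{proof}
Use coordinates and a metric in which the eigenvectors $e_0,\dots,e_{d-1}$ are orthonormal. In this proof $o(1)$ refers to $\epsilon\to0$ and $V\to V^*$, and constants are uniform in $T$ unless stated otherwise. The dominated splitting of $T_0$ persists, so $\rho_1^{(p,s)}\ge\mu_1^p-o(1)$. The first number in \eqref{new} is at most $\mu_0^s+o(1)$. It remains to show that the second stays below $\mu_1^p$ by a fixed amount.

\smallskip
\emph{A rescaled cocycle.} The bundle $E^s$ is spanned by $e_0+\sigma$, where $\sigma\perp e_0$ is $o(1)$ and is uniformly Lipschitz along stable leaves. A conormal covector $\eta$ is determined by the numbers $\eta(e_j)$, $j\ge1$. Pulling back by $T$ replaces them by
$$\mu_j\eta(e_j)+\epsilon\sum_{i\ge1}\bigl(\partial_jV_i-(\sigma_i\circ T)\,\partial_jV_0\bigr)\,\eta(e_i)\,.$$
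We use the coordinates $\eta_1=\eta(e_1)$ and $\eta_j=\eta(e_j)/\epsilon$ for $j\ge2$, with their Euclidean norm. The pull-back becomes a matrix $N(w)$, uniformly Lipschitz along stable leaves. It converges uniformly to
$$N^0(w):\quad\eta_1\mapsto\mu_1\eta_1\,,\qquad\eta_j\mapsto\mu_j\eta_j+\phi_j(w)\eta_1\quad(j\ge2)\,,$$
where $\phi_j=\partial_jV_1^*$.

Put $N_m(w)=N(w)\cdots N(T^{m-1}w)$. For the limit cocycle, $\|N_m^0\|\le C\mu_{d-1}^m$ and $\|(N^0_m)^{-1}\|\le C\mu_1^{-m}$. So, for $w,w'$ on a unit stable segment, the product $\|N_m(w')\|\,\|N_m(w)^{-1}\|\,d(T^mw,T^mw')$ decays exponentially, uniformly in $T$. Hence $N_m(w')N_m(w)^{-1}$ converges uniformly.

The limit is the parallel transport from $w$ to $w'$. Indeed, if $\eta$ is parallel, then $N_m(w)^{-1}\eta(w)$ and $N_m(w')^{-1}\eta(w')$ are the values of one parallel field at $T^mw$ and $T^mw'$, and parallel fields are Lipschitz along leaves by Lemma~\ref{jets}. Thus the transport is uniformly bounded, and converges to the transport defined by the same formula for $N^0$.

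Let $a_n(T)$ be the supremum of $\int_{T^{-n}W}|(T^n)^*\eta|^{2p}|\det N_n|^{-1}$ over unit stable segments $W$ and parallel fields $\eta$ of rescaled length one at the centre. Cover $T^{-n}W$ by unit segments with overlap at most two. On each of them the integrand varies by a bounded factor, so $a_{n+m}\le Ca_na_m$. Also $(U_n^-)^2\le C(\epsilon)a_n$. Hence the second number in \eqref{new} is at most $(Ca_n(T))^{1/2n}$ for every $n$. For fixed $n$, $a_n(T)$ converges to the corresponding number $a_n^0$ for $(T_0,N^0)$. It therefore suffices to prove that
\begin{equation}\label{gain}
\mu_1^{-2pn}a_n^0\to0\qquad(n\to\infty)\,.
\end{equation}

\smallskip
\emph{The limit cocycle.} Let $\eta$ be parallel for $N^0$ along $W$. Then $\eta_1$ is constant, and for $j\ge2$
$$\eta_j(w')-\eta_j(w)=\frac{\eta_1}{\mu_1}\sum_{k\ge0}\Bigl(\frac{\mu_j}{\mu_1}\Bigr)^k\bigl(\phi_j(T_0^kw')-\phi_j(T_0^kw)\bigr)\,.$$
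Define $z=(z_2,\dots,z_{d-1})$ by
$$z_j(w)=\eta_j(w)+\frac{\eta_1}{\mu_1}\sum_{k\ge1}\Bigl(\frac{\mu_1}{\mu_j}\Bigr)^k\phi_j(T_0^{-k}w)\,.$$
The $n$th pull-back of $\eta(w)$ has components $\mu_1^n\eta_1$ and $\mu_j^nz_j(w)+O(\mu_1^n|\eta_1|)$. With $\kappa=\mu_1/\mu_2<1$, it follows that
$$\mu_1^{-2pn}a_n^0\le C\sup_{W,\eta}\int_W\bigl(|\eta_1|+\kappa^{-n}|z|\bigr)^{2p}\,.$$
We have $|\eta_1|+|z|\ge1/C$. So the integral is a continuous function on the compact set of pairs $(W,\eta)$, and it decreases with $n$. By Dini's theorem, \eqref{gain} holds if $z\ne0$ almost everywhere on $W$ for each pair. This is clear if $\eta_1=0$. In general $z_2(w+ue_0)-z_2(w)=\eta_1Z(w,u)/\mu_1$, where
$$Z(w,u)=\sum_{k\in\integer}\kappa^k\bigl(\phi_2(T_0^{-k}(w+ue_0))-\phi_2(T_0^{-k}w)\bigr)\,.$$
The function $Z$ is continuous, since $\mu_0<\kappa<1$.

\smallskip
\emph{Level sets.} Let $\VV_0$ be the space of those $V^*$ for which $Z\equiv0$. It is closed. To see that it is proper, take $V^*=e_1\sin(2\pi\ell\cdot w)$, with an integer covector $\ell$ such that $\ell\cdot e_0\ne0$ and $\ell\cdot e_2\ne0$. Then the terms of $Z(0,u)$ have the same sign, and do not all vanish identically.

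Suppose that some level set of $Z(w,\cdot)$ has positive measure. We use the identities
$$Z(w,u+u')=Z(w,u)+Z(w+ue_0,u')\,,\qquad Z(w,\mu_0u)=\kappa Z(T_0^{-1}w,u)\,.$$
By the first, we can move $w$ so that $0$ is a density point of the zero set of $Z(w,\cdot)$. By the second, $Z(w_*,\cdot)\equiv0$ for any accumulation point $w_*$ of the sequence $T_0^{-k}w$. By the first again, and the density of the line $w_*+\real e_0$, we get $Z\equiv0$. So all level sets are null when $V^*\notin\VV_0$, and \eqref{gain} follows.
\end{proof}

\subsection{The spaces of Baladi and Tsujii}
In the rest of this section, nothing is assumed about the foliations.

The space of \cite[\S4, \S5]{BT2} is the completion of $C^\infty(\XX)$ for a norm which is, in smooth charts, the supremum over $j$ and $\pm$ of
$$2^{c_\pm j}\|\Delta_j\varphi_\pm(D)(\theta_i\varphi)\|_{L^1(\mathcal F)}\,,\qquad c_+=s\,,\quad c_-=p\,.$$
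Here $\varphi_++\varphi_-=1$ is a conical partition of unity (omitted for $j=0$), with $\varphi_+=1$ near $(E^u)^\perp$ and $\varphi_-=1$ near $(E^s)^\perp$. The norm of $L^1(\mathcal F)$ is a supremum of integrals over $d_u$-dimensional Lipschitz graphs. We only need that it dominates the $L^1$ norm on compact sets, and is dominated by $\sup(1+|w|)^d|u(w)|$.

\begin{proposition}\label{BT}
On this space, $\rho_{ess}(\LL)=\rho_1^{(p,s)}$.
\end{proposition}

\begin{proof}
The upper bound is \cite[Theorem 1.1]{BT2}. Fix $n$. Take smooth bumps $0\le A_\alpha\le1$ with small disjoint supports, whose sum is close to $1$ in $L^1$. Take smooth real phases $\phi_\alpha$ such that, at one point of $\supp A_\alpha$, $d\phi_\alpha$ is a unit covector of $(E^s)^\perp$ which is least expanded by $(T^n)^*$. If the supports are small enough, $d\phi_\alpha$ and $d(\phi_\alpha\circ T^n)$ stay in the interior of $\{\varphi_-=1\}$, and have lengths comparable to $1$ and $\lambda_n$ respectively. Put $f_h=\sum A_\alpha e^{i\phi_\alpha/h}$, with $h=2^{-j}$.

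For $\sigma\in C^\infty_c$, and smooth $A$ and $\phi$ with $A$ compactly supported,
$$\sigma(hD)(Ae^{i\phi/h})=\sigma(d\phi)Ae^{i\phi/h}+O\bigl(h(1+|w|)^{-d}\bigr)\,.$$
By nonstationary phase, a component of index $k$ whose symbol vanishes near the range of $d\phi/h$ is $O(2^{-N\max(j,k)}(1+|w|)^{-d})$ for all $N$. Hence $\|f_h\|\le C2^{pj}$ for small $h$, with $C$ independent of $n$.

The same formula, applied to $\LL^nf_h$, shows that the weighted $L^1$ norms of its components of sign $-$ and index $|k-j|\le Cn$ add up to at least $C^{-1}2^{pj}\int|g_n|\lambda_n^p$. These components tend to zero uniformly on compact subsets of the space, because $C^\infty$ is dense. So $\|\LL^n\|_e\ge(Cn)^{-1}\int|g_n|\lambda_n^p$. Using instead the least contracted covectors of $(E^u)^\perp$ gives $\|\LL^n\|_e\ge(Cn)^{-1}\int|g_n|\nu_n^s$.
\end{proof}

\subsection{Arbitrary Banach spaces}
We use the following form of the essential decorrelation radius of \cite{CE}. Let $\hat\rho(p,s)$ be the infimum of the $\rho>0$ for which there is a finite-dimensional $\LL$-invariant space $E\subset\DD^p$ such that each $f\in C^s$ has some $e\in E$ with $\|\LL^n(f-e)\|_{\DD^p}=O(\rho^n)$. In other words, correlations between $C^s$ and $C^{|p|}$ observables are given by finitely many resonances, up to $O(\rho^n)$.

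For an ergodic measure $\mu$, let $h_\mu$ be its entropy, and let $\chi_\mu^+$ and $\chi_\mu^-$ be its largest and smallest Lyapunov exponents. Set
$$\underline\rho(p,s)=\exp\sup_\mu\Bigl\{h_\mu+\int\log\frac{|g|}{J_1}\,d\mu+\max(p\chi^+_\mu,\,s\chi^-_\mu)\Bigr\}\,.$$
By \cite[Lemma 1.4]{BT2}, $\rho_1^{(p,s)}$ is given by the same expression, with the smallest positive and the largest negative exponent.

\begin{theorem}\label{all}
The infimum of $\rho_{ess}(\LL|_\BB)$ over all $\LL$-invariant Banach spaces $\BB$ with continuous inclusions $C^s\subset\BB\subset\DD^p$ equals $\hat\rho(p,s)$. Moreover,
$$\underline\rho(p,s)\le\hat\rho(p,s)\le\rho_1^{(p,s)}\,.$$
The three numbers coincide if each ergodic measure has only two distinct Lyapunov exponents, and in particular if $d=2$.
\end{theorem}

\begin{proof}
If $\rho>\rho_{ess}(\LL|_\BB)$, a spectral subspace of $\LL$ on $\BB$ provides $E$. Conversely, given $\rho$ and $E$, we use the classical adapted norm. The space
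$$Y=\{u\in\DD^p\mid\sup_{n\ge0}\rho^{-n}\|\LL^nu\|_{\DD^p}<\infty\}$$
is complete for this supremum, and $\|\LL|_Y\|\le\rho$. The space $\BB=E+Y$ contains $C^s$, continuously by the closed graph theorem, and $\rho_{ess}(\LL|_\BB)\le\rho$. This proves the first claim. The upper bound follows from \cite{BT2} and the continuity of $\rho_1^{(p,s)}$ in $(p,s)$.

Let $\rho>\hat\rho(p,s)$, with $E$ and $Y$ as above. Since $Y\cap C^s$ has finite codimension in $C^s$, it contains a smooth $f\ne0$. Fix a large $m$ and a smooth function $\Lambda\ge2$ with $\|DT^m\|\le\Lambda\le2\|DT^m\|$ pointwise. Put $\Lambda_n=\prod_{i<n}\Lambda\circ T^{mi}$. Constants may now depend on $m$.

For smooth $\phi$, let $c_{k,n}=\sup|\nabla^k(\phi\circ T^{mn})|/\Lambda_n^k$. The chain rule gives
$$c_{k,n}\le c_{k,n-1}+C2^{-n}\sum_{1\le i<k}c_{i,n-1}\,,$$
so $c_{k,n}$ is bounded in $n$. Consider the test function
$$\phi_n=\overline{f\circ T^{mn}}\cdot\frac{\overline{g_{mn}}}{|g_{mn}|}\cdot\Lambda_n^p\,.$$
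Leibniz' rule and $\sum_{i\le n}\Lambda_i\le2\Lambda_n$ give $|\nabla^k\phi_n|\le C_k\Lambda_n^{k+p}$ for all $k$. They also show that $1/\Lambda_n$ is Lipschitz, uniformly in $n$. It follows that $\phi_n$ is bounded in $C^{|p|}$. To check the H\"older condition at two points $w$, $w'$, use the bound on the next derivative if $d(w,w')\le1/(C\Lambda_n(w))$, and the pointwise bound otherwise. Pairing $\phi_n$ with $\LL^{mn}f$ yields
$$\int|g_{mn}|\,\Lambda_n^p\,|f\circ T^{mn}|^2\le C\rho^{mn}\,.$$

The left side grows at least at the exponential rate given by the pressure of $\log(|g_m|\Lambda^p/J_m)$ for $T^m$. Indeed, by specification, the orbits of a separated set are shadowed by orbits which end, a bounded time later, in a fixed ball where $f\ne0$. The Bowen balls around the latter orbits are disjoint, and have volume comparable to $1/J_{mn}$ \cite[Chapter 4]{Bo}. The variational principle now gives, for each ergodic $\mu$,
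$$\log\rho\ge h_\mu+\int\log\frac{|g|}{J_1}\,d\mu+\frac pm\int\log(2\|DT^m\|)\,d\mu\,.$$
The last term tends to $p\chi_\mu^+$ as $m\to\infty$.

For the other exponent, choose a smooth $f'\ne0$ which annihilates $E$. By uniform boundedness, $|\int f'\,\LL^n\varphi|\le C\rho^n\|\varphi\|_{C^s}$ for all $\varphi$. So the preceding argument applies to $f'$ and the transposed operator, with $-s$ in place of $p$. This operator is associated with $T^{-1}$ and the weight $(g/|\det DT|)\circ T^{-1}$. We get the same inequality, with $s\chi_\mu^-$ as last term.
\end{proof}

\begin{remark}\label{tori}
Both bounds can be attained when they differ. Let $g=1$. For a product of two hyperbolic automorphisms of $\torus^2$, functions of the weaker factor show that $\hat\rho=\rho_1^{(p,s)}$.

Now let $T$ be a toral automorphism with irreducible characteristic polynomial and spectral radius $\mu$. The classical norm form inequality (see \cite{Ka}) gives $|(T^{tr})^nk|\ge\mu^n|k|^{1-d}/C$ for $k\in\integer^d\setminus\{0\}$. So $\LL^n$ maps the mean zero functions of $H^{(d-1)|p'|}$ into $H^{p'}$ with norm $O(\mu^{p'n})$, for any $p'<0$. Letting $p'$ decrease to $p$, we get $\hat\rho=\underline\rho=\mu^p$ if $s\ge(d-1)|p|$.
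\end{remark}

\appendix
\section{The spaces $W^{p,q,t}$}

Suppose that the stable foliation is $C^\infty$, so that we can take each $\Phi_i$ to be the identity. The norm of $W^{p,q,t}(\XX)$ in \cite{Ba} is the sum over $i$ of the $L^t$ norms of $(1+|D|^2)^{p/2}(1+|D_x|^2)^{q/2}(\theta_i\varphi)$. By Plancherel's theorem, $W^{p,s-p,2}=B^{p,s}_{2,2}$.

\begin{proposition}\label{triebel}
If the stable foliation is $C^\infty$, $g=1$ and $2\le t<\infty$, then $\rho_{ess}(\LL|_{W^{p,s-p,t}})$ is the larger of the two numbers in \eqref{new}.
\end{proposition}

\begin{proof}
Call this number $R(p,s,t)$. It is continuous in $(p,s)$, and $R(p,s,t)=R(pt/2,st/2,2)^{2/t}$. Let $2<t<t_1$. Define $\vartheta$ by $1/t=(1-\vartheta)/2+\vartheta/t_1$, and put $(p_0,s_0)=(p,s)/(1-\vartheta)$. Then $W^{p,s-p,t}$ is the complex interpolation space of parameter $\vartheta$ between $H=W^{p_0,s_0-p_0,2}$ and $L^{t_1}$ (see \cite[\S3]{BG}).

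The smoothing operators $R_J\varphi=\sum_i\tilde\theta_i\sum_{j\le J}\Delta_j(\theta_i\varphi)$ are uniformly bounded on $H$ and on $L^{t_1}$, and converge strongly to the identity. Thus $\limsup_J\|(1-R_J)\LL^n\|_H\le C\|\LL^n|_H\|_e$. Interpolation gives
$$\|\LL^n|_{W^{p,s-p,t}}\|_e\le C\|\LL^n|_H\|_e^{1-\vartheta}\,\sup|\det DT^n|^{-\vartheta/t_1}\,.$$
Take $n$th roots, use Theorem~\ref{main} on $H$, and let $t_1\to\infty$. This gives the upper bound.

For $1<t<\infty$, the local $W^{p,q,t}$ norm of $f$ lies, up to constants, between the supremum and the sum of the numbers $2^{pj+ql}\|Q_l\Delta_jf\|_t$. In \S\ref{plow}, the upper bounds on $u_h$ hold for the sum, and the lower bounds on $\bM_nu_h$ hold for the supremum. High frequency components tend to zero uniformly on compact sets, as $C^\infty$ is dense. So the functions $\pi u_h$ prove Lemma~\ref{low} on $W^{p,s-p,t}$, which gives the lower bound.
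\end{proof}

\begin{thebibliography}{99}
\bibitem{Al} S. Alinhac, \emph{Paracomposition et op\'erateurs paradiff\'erentiels}, Comm. Partial Differential Equations \textbf{11} (1986), 87--121.
\bibitem{AGT} A. Avila, S. Gou\"ezel, and M. Tsujii, \emph{Smoothness of solenoidal attractors}, Discrete Contin. Dyn. Syst. \textbf{15} (2006), 21--35.
\bibitem{Ba} V. Baladi, \emph{Anisotropic Sobolev spaces and dynamical transfer operators: $C^\infty$ foliations}, Contemp. Math. \textbf{385} (2005), 123--135; arXiv:math/0408430.
\bibitem{BG} V. Baladi and S. Gou\"ezel, \emph{Good Banach spaces for piecewise hyperbolic maps via interpolation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{26} (2009), 1453--1481; arXiv:0711.1960.
\bibitem{BT1} V. Baladi and M. Tsujii, \emph{Anisotropic H\"older and Sobolev spaces for hyperbolic diffeomorphisms}, Ann. Inst. Fourier \textbf{57} (2007), 127--154.
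\bibitem{BT2} V. Baladi and M. Tsujii, \emph{Dynamical determinants and spectrum for hyperbolic diffeomorphisms}, Contemp. Math. \textbf{469} (2008), 29--68; arXiv:math/0606434.
\bibitem{BKL} M. Blank, G. Keller, and C. Liverani, \emph{Ruelle--Perron--Frobenius spectrum for Anosov maps}, Nonlinearity \textbf{15} (2002), 1905--1973.
\bibitem{Bo} R. Bowen, \emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, Lecture Notes in Math. 470, Springer, 1975.
\bibitem{BS} O. Butterley and D. Smania, \emph{Discontinuous observables as an obstruction for small essential spectral radius}, arXiv:2506.07613.
\bibitem{CE} P. Collet and J.-P. Eckmann, \emph{Liapunov multipliers and decay of correlations in dynamical systems}, J. Stat. Phys. \textbf{115} (2004), 217--254.
\bibitem{CI} P. Collet and S. Isola, \emph{On the essential spectrum of the transfer operator for expanding Markov maps}, Comm. Math. Phys. \textbf{139} (1991), 551--557.
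\bibitem{GL} S. Gou\"ezel and C. Liverani, \emph{Banach spaces adapted to Anosov systems}, Ergodic Theory Dynam. Systems \textbf{26} (2006), 189--217.
\bibitem{GuL} V. M. Gundlach and Y. Latushkin, \emph{A sharp formula for the essential spectral radius of the Ruelle transfer operator on smooth and H\"older spaces}, Ergodic Theory Dynam. Systems \textbf{23} (2003), 175--191.
\bibitem{HPS} M. Hirsch, C. Pugh, and M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.
\bibitem{Ka} Y. Katznelson, \emph{Ergodic automorphisms of $\torus^n$ are Bernoulli shifts}, Israel J. Math. \textbf{10} (1971), 186--195.
\bibitem{Ki} A. Yu. Kitaev, \emph{Fredholm determinants for hyperbolic diffeomorphisms of finite smoothness}, Nonlinearity \textbf{12} (1999), 141--179.
\bibitem{Ts} M. Tsujii, \emph{Virtually expanding dynamics}, arXiv:2203.16103.
\end{thebibliography}

\end{document}
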